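\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\GG}{\mathbf G}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\dev}{\operatorname{dev}}
\renewcommand{\Re}{\operatorname{Re}}
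\renewcommand{\Im}{\operatorname{Im}}

\title{A sub-Riemannian Lie group in which\\ every ball has infinite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection*{An overview}

Two subjects meet in this paper: optimal control problems with symmetry, and the topology of metric balls.

J\'o\'zwikowski \cite{J} and Grabowski--J\'o\'zwikowski \cite{GJ} formulate an invariant optimal control problem on an algebroid, where a homotopy class of admissible paths takes the place of the end-point. The basic case is a Lie algebra, with controls in a generating Euclidean subspace and a quadratic cost. The homotopy classes then form the simply connected Lie group. For a fixed time interval, the optimal cost is a multiple of the squared sub-Riemannian distance from the identity.

The maximum principle supplies candidates for optimal trajectories. What one ultimately wants is a description of the optimal cost and of its sublevel sets, the balls. For a nilpotent Lie algebra all the data are polynomial and all points of the group are alike, so one may expect these sets to have a finite topological description. We show that this can fail for every ball of the group at once.

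\subsection*{The topology of sub-Riemannian balls}

Montgomery \cite[Section 10.3]{M} asked whether sufficiently small sub-Riemannian balls are homeomorphic to Euclidean balls. In a Carnot group the dilations show that all balls are; see \cite{LN} for finer results. Baryshnikov \cite{B} treated distributions of step two. Rizzi and Rovelli \cite{RR} proved that small balls and spheres are standard under an index condition on the abnormal minimisers of the nilpotent approximation. They ask whether, in general, small balls are at least contractible.

A related line of research looks for a tame class of sets containing the spheres of analytic structures. For generic analytic structures of rank at least three, small balls are subanalytic \cite{AG}. The flat Martinet sphere is not \cite{ABCK}, but in the integrable Martinet case the sphere still belongs to the log-exp category \cite{BT}.

\subsection*{The main result}

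We write $B(g,r)$, $\ol B(g,r)$ and $S(g,r)$ for the sets of points whose distance from $g$ is less than, at most, and equal to $r$. A space $X$ has \emph{infinite topological type} if its \v Cech cohomology $\check H^*(X;\Z_2)$ is infinite-dimensional. For open balls this is ordinary singular cohomology.

\begin{theorem}\label{thm:main}
There is a connected, simply connected nilpotent Lie group $\GG$ with a left-invariant sub-Riemannian metric such that, for every $g\in\GG$ and every $r>0$, each of the sets
\[
B(g,r),\qquad \ol B(g,r),\qquad S(g,r)
\]
has infinite topological type.
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item[(a)] No ball of $\GG$ is contractible, or homotopy equivalent to a finite complex. No closed ball and no sphere of $\GG$ is locally contractible. In particular, no sphere is a topological manifold.
\item[(b)] There are a compact, real-analytic, equiregular sub-Riemannian manifold and $r_0>0$ such that all its balls and spheres of radius less than $r_0$ have infinite topological type.
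\item[(c)] In exponential coordinates, the unit sphere of the free Carnot group of rank $18$ and step $152$ is not definable in any o-minimal expansion of the real field.
\end{enumerate}
\end{corollary}

\subsection*{Discussion of the main result}

The point of Theorem \ref{thm:main} is homogeneity. A pathology at an exceptional centre would leave room for a positive theory: for almost every centre, for a suitable sequence of radii, for structures that are both analytic and equiregular, or at least for Lie groups. The theorem excludes all of these. It also shows that the tangent cone does not determine the topology of small balls even in a homogeneous space, since the tangent cone of $\GG$ is a Carnot group.

Homogeneity is also the main difficulty. We cannot modify the structure separately at different places or scales, and every condition imposed on a path brings all its translates with it. The proof has four ingredients.
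\begin{itemize}
\item \emph{Symmetry.} By Smith theory, it suffices to show that a ball meets the fixed set of a finite $2$-group of isometries in infinitely many separated pieces. A path ending at a fixed point satisfies integral constraints, which we can design.
\item \emph{Resonance.} Two of the constraints prescribe a positive value of a quadratic form. Along circles, such a form has a positive direction only when a certain quantity determined by the areas lies on a prescribed side of an integer.
\item \emph{Rigidity.} Another constraint forces a loop with excess energy $\eps$ to be within $\eps^{3/2}$ of a circle. The isoperimetric inequality alone gives $\eps^{1/2}$. The improved estimate makes it too expensive to avoid the resonance by deforming the circle. The optimal cost on the fixed set therefore has a well for each pair of large, comparable integers.
\item \emph{Products.} In a product of $62$ copies, the levels of the wells are spaced more finely than the wells are deep. Every radius then meets infinitely many wells.
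\end{itemize}

Several tools are classical. We use Chen's iterated integrals \cite{C}, the Smith--Floyd inequality \cite{Br}, and Hurwitz's Fourier proof of the isoperimetric inequality. Steering by sinusoids with integer frequencies is familiar from \cite{MS}. The rigidity estimate is modelled on the proofs of minimality of abnormal curves by Montgomery \cite{M94} and Liu--Sussmann \cite{LS}.

Our group has rank $1116$ and step at most $152$; these numbers are not optimised. The argument does not identify the degrees in which the cohomology is infinite-dimensional, and it does not decide whether the spheres of $\GG$ are connected.

\subsection*{Organisation of the paper}

Section \ref{sec:paths} introduces the functionals of paths that we need. In Section \ref{sec:group} we construct a group $G$, of which $\GG$ will be a power. Section \ref{sec:lemmas} contains the two main estimates, and Section \ref{sec:proof} proves the results stated above. The topological facts we use are collected in the Appendix.

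\section{Functionals of paths}\label{sec:paths}

In this section we fix notation and recall how iterated integrals define functions on a free nilpotent group. We then construct the quadratic forms responsible for the resonance.

\subsection*{Notation}

A \emph{path} is an $H^1$ map from a compact interval, normally $[0,2\pi]$, to a Euclidean space. A \emph{loop} is a closed path on $[0,2\pi]$, extended periodically. We put
\[
\|f\|^2=\frac1{2\pi}\int_0^{2\pi}|f|^2\dd t,\qquad
\wh f(n)=\frac1{2\pi}\int_0^{2\pi}fe^{-int}\dd t,\qquad
A(f)=\frac1{2\pi}\Im\int\bar f\,\dd f ,
\]
the last two for complex-valued $f$. We call $A(f)$ the \emph{area} of $f$, and $\cE(x)=\|\dot x\|^2$ the \emph{energy} of a path $x$. For a loop, $A(f)=\sum n|\wh f(n)|^2$. For a loop of mean zero,
\begin{equation}\label{eq:sob}
\|f\|_\infty^2\le C\|f\|\,\|\dot f\|\le C\|\dot f\|^2 .
\end{equation}

\subsection*{Iterated integrals}

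Let $E$ be a Euclidean space, and let $\F$ be the simply connected free nilpotent Lie group of step $152$ generated by $E$. For a path $x$ in $E$, let $\dev(x)\in\F$ be the end-point of the trajectory of the left-invariant system with control $\dot x$, starting at the identity $\one$. The map $\dev$ is onto and takes concatenation to multiplication.

For polynomial one-forms $\omega,\omega'$ on $E$ write
\[
\int_x\omega\omega'=\iint_{s<t}\omega_{x(s)}(\dot x(s))\,\omega'_{x(t)}(\dot x(t))\,\dd s\,\dd t .
\]
We consider linear combinations $\Phi$ of integrals $\int\omega$ and $\int\omega\omega'$ of total degree at most $152$ in $(x,\dot x)$. Fix $p\in E$. For paths with $x(0)=0$, the shuffle formula expresses $\Phi(x+p)$ through iterated integrals of $\dot x$ of order at most $152$. Hence $\Phi(x+p)$ is a polynomial function of $\dev(x)$; see \cite{C}.

Suppose a path $x_1$ ends where a path $x_2$ begins, and let $\ell$ be a loop based at that point. Splitting the domain of integration gives
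\begin{equation}\label{eq:chen}
\int_{x_1\ell x_2}\omega\omega'-\int_{x_1x_2}\omega\omega'
=\int_\ell\omega\omega'+\int_{x_1}\omega\int_\ell\omega'+\int_\ell\omega\int_{x_2}\omega' .
\end{equation}

\subsection*{Kernels and their symbols}

For a kernel $K(s,t)$ and a complex path $v$ put
\[
Q(K;v)=2\pi i\iint_{0<s<t<2\pi}K(s,t)\,\ol{\dot v(s)}\,\dot v(t)\,\dd s\,\dd t .
\]
Let $\psi(\tau)=\sum_{|\nu|\le M}\psi_\nu e^{i\nu\tau}$ satisfy $\psi(0)=0$. Its \emph{symbol} is
\[
\wt\psi(n)=\sum_{|\nu|\le M}\frac{\psi_\nu}{n-\nu},\qquad |n|>M .
\]

\begin{lemma}\label{lem:symbol}
Let $\theta:[0,2\pi]\to\R$ be continuous and non-decreasing, with $\theta(2\pi)=\theta(0)+2\pi$. Put $v_n=\int e^{in\theta}\dd v$. Then
\[
Q\big(\psi(\theta(t)-\theta(s));v\big)=\sum_{|n|>M}\wt\psi(n)|v_n|^2
+O\Big(\|\dot v\|\max_{|n|\le M}|v_n|\Big),
\]
with a constant depending only on $\psi$ and $M$.
\end{lemma}

\begin{proof}
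Put $\tau=\theta(t)-\theta(s)\in[-2\pi,2\pi]$. Since $\theta$ is monotone and $\psi(0)=0$, we may integrate $1_{\{\tau>0\}}\psi(\tau)$ over the whole square.

Let $\chi$ be the $2\pi$-periodic function equal to $\frac12-\frac{\tau}{2\pi}$ on $(0,2\pi)$. Then $\wh\chi(n)=1/(2\pi in)$ for $n\neq0$, and on $[-2\pi,2\pi]$ we have
\[
1_{\{\tau>0\}}\psi(\tau)=\chi(\tau)\psi(\tau)+\Big(\frac12+\frac\tau{2\pi}\Big)\psi(\tau).
\]
The function $\chi\psi$ is periodic and Lipschitz, so its Fourier series converges absolutely. Its contribution is $2\pi i\sum_n\wh{\chi\psi}(n)|v_n|^2$, and $2\pi i\,\wh{\chi\psi}(n)=\wt\psi(n)$ for $|n|>M$. The terms with $|n|\le M$ belong to the error.

The second summand is a finite sum of products of a function of $s$ and a function of $t$. In each product one factor is $e^{-i\nu\theta(s)}$ or $e^{i\nu\theta(t)}$ with $|\nu|\le M$. The other factor is bounded if we normalise $\theta(0)=0$, which does not change $|v_n|$. So this summand also belongs to the error.
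\end{proof}

For $m\ge1$ and $0\le b\le m$ let $\psi_{m,b}(\tau)=(e^{i\tau}-1)^m(e^{-i\tau}-1)^b$. This equals $(-1)^be^{-ib\tau}(e^{i\tau}-1)^{m+b}$. The formula for the finite differences of $1/n$ therefore gives
\begin{equation}\label{eq:symbol}
\wt\psi_{m,b}(n)=\frac{(-1)^b(m+b)!}{\prod_{\nu=-b}^m(n-\nu)} .
\end{equation}

For integers $|n|>7$ and real $q>0$ define
\begin{equation}\label{eq:mu}
\mu_\pm(n,q)=-\frac{(nq-1)\big((n\pm\frac12)q-1\big)}{\prod_{\nu=1}^5(n^2-\nu^2)} .
\end{equation}
The essential property of these functions is that
\begin{equation}\label{eq:sign}
\mu_\pm(n,q)>0\quad\Longleftrightarrow\quad 1/q\text{ lies strictly between }n\text{ and }n\pm\tfrac12 .
\end{equation}

Write $\Delta f=f(t)-f(s)$. Given complex paths $\zeta$ and $u$, consider the product of $2m$ factors
\[
\ol{\zeta(s)}^{\,m-b}\;\ol{\Delta\zeta}^{\,b}\;(\Delta\zeta)^m,\qquad 0\le b\le m .
\]
Replace $\zeta$ by $u$ in the first $\nu$ and in the last $\nu$ factors. A rational linear combination of the resulting products, over $b$, will be called a \emph{kernel of type $(m,\nu)$}. For $\zeta=e^{i\theta}$ and $u=\lambda e^{i\theta}$, such a kernel equals $|\lambda|^{2\nu}\psi(\theta(t)-\theta(s))$, where $\psi$ is the same combination of the $\psi_{m,b}$. We call $\wt\psi$ the symbol of the kernel.

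\begin{lemma}\label{lem:kernels}
For $\nu=0,1,2$ there are kernels $K^+_\nu$ of type $(5,\nu)$ and $K^-_\nu$ of type $(5+\nu,\nu)$ such that the symbol of $K^\pm_\nu$ is the coefficient of $q^\nu$ in $\mu_\pm(n,q)$.
\end{lemma}

\begin{proof}
Over the common denominator $\prod_{|\nu'|\le m}(n-\nu')$, the numerators of \eqref{eq:symbol} have degrees $m-b=0,\dots,m$. So every rational numerator of degree at most $m$ can be obtained. For $m\ge5$, the coefficient of $q^\nu$ in \eqref{eq:mu} has a numerator of degree $\nu+1+2(m-5)$ over this denominator. This is at most $m$ in each of the required cases.
\end{proof}

We fix these kernels and put
\[
F_\pm(\zeta,u;v)=\Re\sum_{\nu=0}^2Q\big(K_\nu^\pm(\zeta,u);v\big).
\]
Their behaviour under translation will be important. Adding constants to $\zeta$ and $u$ changes a kernel only by terms in which between one and seven of the factors $\ol{\zeta(s)}$, $\ol{u(s)}$ are replaced by constants. We call these the \emph{extra terms}. If $(\zeta,u)$ is multiplied by $e^{i\phi}$, an extra term is multiplied by $e^{in\phi}$ for some $1\le n\le7$.

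\section{The group and its fixed points}\label{sec:group}

We now construct a nilpotent group $G$ with a finite group of symmetries $\Gamma$. We show that paths ending at fixed points satisfy a list of constraints, and we exhibit explicit loops that end at fixed points.

\subsection*{The constraints}

Let $E=\C^9$, with coordinates
\[
x=(\zeta_1,\zeta_2,u,v_+,v_-,\xi_{76},\xi_{77},\eta_{76},\eta_{77}).
\]
Throughout, $l\in\{76,77\}$. We call $\xi_l$ and $\eta_l$ the \emph{auxiliary coordinates of frequency $l$}. Let $\delta>0$ be a small rational number, to be fixed in Lemma \ref{lem:first}, and put
\[
\Lambda=1+2(76+77)\delta .
\]

Let $\cP$ be the space of real polynomials spanned by $|\zeta_1|^2$, $|\zeta_2|^2$ and the real-affine functions of $(\zeta_1,\zeta_2,u)$. It is invariant under translations and dilations. We use the same letter for $P\in\cP$ and for the function $P(x(t))$, and set
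\[
I_l(P)=\iint_{s<t}\ol{\xi_l(s)}\,\eta_l(t)\,\dd P(s)\,\dd P(t),\qquad
R(x)=\Re Q\big(|\Delta u|^{150};\xi_{76}\big).
\]

\begin{definition}
The \emph{constraints} are the following functionals. Here $\zeta$ stands for either of $\zeta_1,\zeta_2$.
\begin{enumerate}
\item[(C1)] The integrals $\int f\,\dd w$, where
\begin{itemize}
\item $f=1$ and $w$ is any coordinate; or
\item $(f,w)$ is $(\bar\zeta_1,\zeta_2)$, $(\bar\zeta_2,\zeta_1)$ or $(u,\zeta)$; or
\item $w$ is auxiliary of frequency $l$, and $f\in\cP$ or $f\in\{\zeta^n,\bar\zeta^n\}$ with $0<n<l$; or
\item $w=v_\pm$ and $f\in\{\zeta^n,\bar\zeta^n\}$ with $0<n\le7$.
\end{itemize}
\item[(C2)] $A(w)-\delta\big(A(\zeta_1)-A(\zeta_2)\big)$, for each auxiliary $w$.
\item[(C3)] $(76^2-1)I_{76}(P)-(77^2-1)I_{77}(P)$, for each $P\in\cP$.
\item[(C4)] $F_\pm(\zeta_1,u;v_\pm)-F_\pm(\zeta_2,u;v_\pm)-R(x)$, for both signs.
\end{enumerate}
A loop $x$ \emph{satisfies} a constraint $\Phi$ if $\Phi(x+p)=0$ for every $p\in E$.
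\end{definition}

Constraint (C4) produces the resonance, and (C3) the rigidity. Constraints (C1) and (C2) fix the frequencies and amplitudes of the auxiliary coordinates and remove unwanted Fourier modes.

The conditions (C1)--(C3) are preserved by dilations of loops, but (C4) is not. For $a>0$ put $a_+=1$ and $a_-=a$. Then (C4) vanishes on $\sqrt a\,x$ if and only if
\begin{equation}\label{eq:scaled}
\Re\sum_{\nu=0}^2a_\pm^\nu\,Q\big(K_\nu^\pm(\zeta_1,u)-K_\nu^\pm(\zeta_2,u);v_\pm\big)=a^{70}R(x).
\end{equation}

Let us evaluate $R$ and $I_l$ on circles. By \eqref{eq:symbol}, $\wt\psi_{75,75}(-76)=1/151$. Lemma \ref{lem:symbol} then shows that
\begin{equation}\label{eq:R}
R(x)=R_0|\lambda|^{150}\quad\text{if}\quad u=\lambda e^{it},\quad \xi_{76}=\alpha_\xi e^{76it},\quad 76|\alpha_\xi|^2=\delta,
\end{equation}
where $R_0=4\pi^2\cdot76\,\delta/151>0$.

For a loop with $\int P\,\dd\xi_l=\int P\,\dd\eta_l=0$, two integrations by parts give
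\begin{equation}\label{eq:parts}
I_l(P)=\frac12\int P^2\big(\eta_l\,\dd\bar\xi_l-\bar\xi_l\,\dd\eta_l\big)
+\iint_{s<t}P(s)P(t)\,\dd\bar\xi_l(s)\,\dd\eta_l(t).
\end{equation}
Suppose that $\xi_l=\alpha_\xi e^{ilt}$, $\eta_l=\alpha_\eta e^{ilt}$, and that $P$ is any real loop with $\wh P(\pm l)=0$. Then the right-hand side of \eqref{eq:parts} equals
\begin{equation}\label{eq:I}
2\pi i\,l\bar\alpha_\xi\alpha_\eta\sum_{|n|\ne l}\Big(\frac l{n+l}-1\Big)|\wh P(n)|^2
=2\pi i\,l\bar\alpha_\xi\alpha_\eta\sum_{|n|\ne l}\frac{n^2}{l^2-n^2}|\wh P(n)|^2,
\end{equation}
where we used $|\wh P(n)|=|\wh P(-n)|$. The combination in (C3) thus leads to the multiplier
\begin{equation}\label{eq:mult}
\frac{(76^2-1)n^2}{76^2-n^2}-\frac{(77^2-1)n^2}{77^2-n^2}
=\frac{153\,n^2(n^2-1)}{(76^2-n^2)(77^2-n^2)} .
\end{equation}
It vanishes for $|n|\le1$. It is bounded below by a positive constant on the integers with $|n|\notin\{0,1,76,77\}$.

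\subsection*{The construction of the group}

Let $T\cong\Z_8^7$ act on $E$ by multiplying
\[
\zeta_1,\quad\zeta_2,\quad u,\quad v_+,\quad v_-,\quad(\xi_{76},\xi_{77}),\quad(\eta_{76},\eta_{77})
\]
by independent eighth roots of unity. Let $\sigma$ exchange $\zeta_1$ with $\zeta_2$, conjugate the auxiliary coordinates, and fix $u$ and $v_\pm$. This involution normalises $T$. Hence $\Gamma=T\rtimes\langle\sigma\rangle$ is a finite $2$-group of orthogonal maps of $E$. It acts on $\F$ by automorphisms, and $\dev$ is equivariant.

Let $\cW$ be the real span of the real and imaginary parts of the functionals $x\mapsto\Phi(x+p)$, where $\Phi$ is a constraint, $p\in E$ and $x(0)=0$. We regard $\cW$ as a space of polynomials on $\F$. It is $\Gamma$-invariant. Indeed, $\Gamma$ permutes the functionals in (C1), and those in (C3), up to constant factors and conjugation. The functionals (C2) and (C4) are $T$-invariant and change sign under $\sigma$.

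We also need the two $\Gamma$-invariant polynomials
\[
z=A(\zeta_1)+A(\zeta_2),\qquad y=A(u).
\]
Define
\[
\cN=\big\{g\in\F:\ f(g_1gg_2)=f(g_1g_2)\ \text{ for all }g_1,g_2\in\F\text{ and }f\in\cW\cup\{y,z\}\big\}.
\]
This is a $\Gamma$-invariant normal subgroup. It is an algebraic subgroup of a unipotent group, so it is connected. Therefore
\[
G=\F/\cN
\]
is a simply connected nilpotent Lie group. The action of $\Gamma$, the functions in $\cW$, and the functions $y,z$ all descend to $G$.

Since $\cW$ contains the increments of all coordinates, $E$ embeds in the Lie algebra of $G$ as a generating subspace. We give $G$ the corresponding left-invariant sub-Riemannian distance $d$, for which $\Gamma$ acts by isometries. We say that a path $x$ \emph{ends at} $g$ if $g=\dev(x)\cN$. The optimal cost is
\[
V(g)=\inf\{\cE(x):\ x\text{ ends at }g\}=\frac{d(\one,g)^2}{4\pi^2}.
\]

\subsection*{Paths ending at fixed points}

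Let $G^\Gamma$ denote the fixed set of $\Gamma$.

\begin{lemma}\label{lem:fixed}
A path that ends at a point of $G^\Gamma$ is a loop and satisfies all the constraints.
\end{lemma}

\begin{proof}
We may assume $x(0)=0$. For $\gamma\in\Gamma$, the paths $\gamma x$ and $x$ end at the same point. So $\Phi(\gamma x+p)=\Phi(x+p)$ for every constraint $\Phi$ and every $p$.

In (C1), rotating $w$ leaves $f$ unchanged and multiplies the integral by a non-trivial root of unity. Hence these integrals vanish, and in particular $x$ is a loop.

On loops, (C2) is translation-invariant and odd under $\sigma$, so it vanishes.

For (C3), average over the rotations of the auxiliary coordinates. What remains is a constant multiple of $\iint_{s<t}\dd P(s)\,\dd P(t)=\frac12(\int\dd P)^2=0$.

For (C4), average over the simultaneous rotations of $\zeta_1,\zeta_2,u$. This removes the extra terms, while $R$ is unaffected by translations and rotations. Thus $\Phi(x+p)=\Phi(x)$. Finally, $\Phi(x)=\Phi(\sigma x)=-\Phi(x)$.
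\end{proof}

\begin{lemma}\label{lem:loops}
Let $j,k>7$ be integers, and let $a,q,\varrho_+,\varrho_->0$ satisfy
\begin{equation}\label{eq:balance}
\mu_+(k,q)\varrho_+^2=\mu_-(j,aq)\varrho_-^2=R_0a^{70}q^{75}.
\end{equation}
Then there is $g\in G^\Gamma$ with
\[
z(g)=a,\qquad y(g)=aq,\qquad V(g)\le\Lambda a+aq+\frac{a(\varrho_+^2+\varrho_-^2)}{4\pi^2}.
\]
\end{lemma}

\begin{proof}
Let $\ell=\sqrt a\,x$, where $x$ is the loop
\[
\zeta_1=e^{it},\quad\zeta_2=0,\quad u=\sqrt q\,e^{it},\quad
v_+=\frac{\varrho_+e^{-ikt}}{2\pi k},\quad v_-=\frac{\varrho_-e^{-ijt}}{2\pi j},\quad
\xi_l=\eta_l=\sqrt{\delta/l}\;e^{ilt}.
\]
It has the stated areas and energy. We must show that it ends at a fixed point.

\emph{Step 1: $\ell$ satisfies the constraints.} In (C1), on any translate of $\ell$, no frequency of $f$ is opposite to the frequency of $\dot w$. So these integrals vanish. Constraint (C2) is clear.

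Along a translate of $\ell$, every $P\in\cP$ has only the frequencies $0,\pm1$. Then $P^2$ has no frequency $\pm l$, so translating $\xi_l$ and $\eta_l$ does not change \eqref{eq:parts}. Now (C3) follows from \eqref{eq:I} and \eqref{eq:mult}.

In (C4) the terms with $\zeta_2$ vanish on all translates, since every kernel contains a factor $\Delta\zeta_2$. On $\ell$ itself, Lemmas \ref{lem:symbol} and \ref{lem:kernels} and formula \eqref{eq:R} turn \eqref{eq:scaled} into \eqref{eq:balance}. The extra terms are combinations of $e^{i(ns+n't)}$ with $|n|,|n'|\le7$ and $n+n'\ne0$. They contribute nothing, because
\[
\iint_{s<t}e^{i(n+k)s}e^{i(n'-k)t}\,\dd s\,\dd t
=\frac1{i(n+k)}\int_0^{2\pi}\big(e^{i(n+n')t}-e^{i(n'-k)t}\big)\dd t=0,
\]
and likewise with $j$ in place of $k$.

\emph{Step 2: inserting $\ell$ into a path changes no constraint.} Expand (C3) and (C4) into integrals $\int\omega\omega'$. Up to conjugation, the forms that occur are:
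\begin{itemize}
\item $w\,\dd P$, with $w$ auxiliary and $P\in\cP$;
\item $f\,\dd v_\pm$, with $f$ a monomial of degree at most $7$ in $(\zeta,u)$ and at most $7$ in $(\bar\zeta,\bar u)$;
\item $f\,\dd\xi_{76}$, with $f$ a monomial of degree at most $75$ in $u$ and at most $75$ in $\bar u$.
\end{itemize}
Comparing frequencies, we see that each has integral zero over every translate of $\ell$. By Step 1 and \eqref{eq:chen},
\[
f(g_1\dev(\ell)g_2)=f(g_1g_2)\qquad\text{for all }f\in\cW,\ g_1,g_2\in\F .
\]

Since $\cW$ is $\Gamma$-invariant, the same holds for $\gamma\ell$, for every $\gamma\in\Gamma$. Inserting either $\ell$ or $\gamma\ell$ into a path adds $a$ to $z$ and $aq$ to $y$. Hence $\dev(\gamma\ell)\dev(\ell)^{-1}\in\cN$, as required.
\end{proof}

\section{Technical lemmas}\label{sec:lemmas}

This section describes the loops that satisfy (C1)--(C3) and have nearly minimal energy. The first lemma shows that their excess energy controls the squared $H^1$ distance $\eps$ from a configuration of circles. The second shows that, after a monotone reparametrisation of the circles, the $L^2$ distance of $\zeta_1$ and $u$ from them is of order $\eps^{3/2}$.

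Throughout the section, $x$ is a loop of mean zero that satisfies (C1)--(C3) and
\begin{equation}\label{eq:standing}
A(\zeta_1)=1\ge A(\zeta_2),\qquad \cE(x)\le(\Lambda+\delta)z(x).
\end{equation}
We split off the principal Fourier modes:
\[
\zeta_1=\alpha e^{it}+h,\qquad u=\alpha_ue^{it}+h_u,\qquad w=\alpha_we^{ilt}+h_w .
\]
Here $w$ is auxiliary of frequency $l$, and $\wh h(1)=\wh h_u(1)=\wh h_w(l)=0$. The \emph{deviation} of $x$ is
\[
\eps=\|\dot h\|^2+\|\dot h_u\|^2+\sum_w\|\dot h_w\|^2+\|\dot\zeta_2\|^2+\|\dot v_+\|^2+\|\dot v_-\|^2 .
\]
From the Fourier formula for areas and from (C2),
\begin{equation}\label{eq:amp}
|z(x)-1|\le\eps,\qquad|\alpha|^2=1+O(\eps),\qquad|\alpha_u|^2=y(x)+O(\eps),\qquad l|\alpha_w|^2=\delta+O(\eps).
\end{equation}

\subsection*{First lemma}

\begin{lemma}[stability]\label{lem:first}
If $\delta$ is sufficiently small, then every such loop satisfies
\[
\cE(x)\ge\Lambda\max\{1,z(x)\}+y(x)+\frac\eps{100}.
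\]
\end{lemma}

\begin{proof}
In this proof the implied constants do not depend on $\delta$. For a loop $f$ put
\[
D_m(f)=\|\dot f\|^2-mA(f)=\sum_nn(n-m)|\wh f(n)|^2 .
\]
Then $D_1(f)\ge\frac12\sum_{n\ne1}n^2|\wh f(n)|^2$.

By \eqref{eq:standing}, $z\le2$ and $\cE-z\le614\,\delta$. On the other hand, $\cE-z$ is the sum of $D_1(\zeta_1)$, $D_1(\zeta_2)$ and the energies of the other coordinates. Hence $\|\dot h\|^2$, $\|\dot u\|^2$ and all $\|\dot w\|^2$ are $O(\delta)$, and $|\alpha|^2=1+O(\delta)$.

The constraint $\int\bar\zeta_1\dd\zeta_2=0$ gives $|\alpha|\,|\wh\zeta_2(1)|\le\|h\|\,\|\dot\zeta_2\|$. Therefore
\begin{equation}\label{eq:A2}
A(\zeta_2)\le|\wh\zeta_2(1)|^2+\tfrac12\|\dot\zeta_2\|^2\le\big(\tfrac12+O(\delta)\big)\|\dot\zeta_2\|^2 .
\end{equation}
For $0<n<l$, the constraint $\int\bar\zeta_1^{\,n}\dd w=0$ and \eqref{eq:sob} give $\wh w(n)=O(\|\dot h\|\,\|\dot w\|)$. For $n<0$ and for $n>l$ we have $n(n-l)\ge n^2/78$. Thus
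\begin{equation}\label{eq:Dl}
D_l(w)\ge\tfrac1{78}\|\dot h_w\|^2-O(\delta)\|\dot h\|^2 .
\end{equation}

By (C2), $\sum_wlA(w)=(\Lambda-1)(1-A(\zeta_2))$. Consequently
\begin{align*}
\cE-\Lambda\max\{1,z\}-y={}&D_1(\zeta_1)+D_1(u)+\sum_wD_l(w)+\|\dot v_+\|^2+\|\dot v_-\|^2\\
&+\|\dot\zeta_2\|^2-(\Lambda-1)A(\zeta_2)-\Lambda\max\{0,A(\zeta_2)\}.
\end{align*}
By \eqref{eq:A2}, the second line is at least $(\frac12-O(\delta))\|\dot\zeta_2\|^2$. For small $\delta$, the negative terms in \eqref{eq:Dl} are absorbed by $D_1(\zeta_1)\ge\frac12\|\dot h\|^2$. The assertion follows.
\end{proof}

We fix such a rational $\delta$ once and for all. From now on, constants may depend on it.

\subsection*{Second lemma}

\begin{lemma}[rigidity]\label{lem:second}
Suppose that $\eps$ is sufficiently small. Then there are bounded numbers $c_1,c_2,\lambda\in\C$ and a continuous non-decreasing function $\theta$ with $\theta(2\pi)=\theta(0)+2\pi$ such that
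\[
\|\zeta_1-c_1-e^{i\theta}\|+\|u-c_2-\lambda e^{i\theta}\|+\big||\lambda|^2-y(x)\big|=O(\eps^{3/2}).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an inequality for elements of $\cP$.} We claim that
\begin{equation}\label{eq:key}
\|P\|\le C\eps\|\dot P\|\qquad\text{whenever }P\in\cP\text{ and }\wh P(0)=\wh P(\pm1)=0 .
\end{equation}

Put $\varpi_l=l\bar\alpha_{\xi_l}\alpha_{\eta_l}$, so that $|\varpi_l|=\delta+O(\eps)$. The element $P_1=\Re(\bar\alpha\zeta_1)$ of $\cP$ differs from $\cos t$ by $O(\sqrt\eps)$ in $H^1$. By \eqref{eq:I},
\[
(l^2-1)I_l(P_1)=\pi i\varpi_l+O(\sqrt\eps).
\]
Thus (C3) gives $\varpi_{77}=\varpi_{76}+O(\sqrt\eps)$.

Now let $P$ be as in \eqref{eq:key}. Formula \eqref{eq:parts} applies by (C1), and its right-hand side contains no derivative of $P$. Replace $\xi_l$ and $\eta_l$ there by their principal modes. This changes the first term by $O(\sqrt\eps\,\|P\|\,\|P\|_\infty)$ and the second by $O(\sqrt\eps\,\|P\|^2)$.

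The constraint $\int P\,\dd\xi_l=0$ gives $\wh P(\pm l)=O(\sqrt\eps\,\|P\|)$. Removing the modes $\pm76,\pm77$ from $P$ therefore causes a further error $O(\sqrt\eps\,\|P\|^2)$. We can now use \eqref{eq:I}, and replace $\varpi_{77}$ by $\varpi_{76}$ with an error of the same size. By (C3) and the positivity of \eqref{eq:mult},
\[
\|P\|^2\le C\sqrt\eps\,\|P\|\,\|P\|_\infty .
\]
Together with \eqref{eq:sob}, this gives $\|P\|^2\le C\eps\|P\|_\infty^2\le C\eps\|P\|\,\|\dot P\|$, which proves \eqref{eq:key}.

\emph{Step 2: the radius of $\zeta_1$.} The first Fourier coefficient of $|\zeta_1-c_1|^2$ is
\[
\wh{|\zeta_1|^2}(1)-\bar c_1\alpha-c_1\ol{\wh h(-1)} .
\]
Both $\wh{|\zeta_1|^2}(1)$ and $\wh h(-1)$ are $O(\sqrt\eps)$. So this coefficient vanishes for some $c_1=O(\sqrt\eps)$.

Put $\zeta=\zeta_1-c_1$ and $P=|\zeta|^2-\|\zeta\|^2$. Then $\|\dot P\|=O(\sqrt\eps)$, and \eqref{eq:key} gives $\|P\|=O(\eps^{3/2})$. Since $\zeta$ is $O(\sqrt\eps)$-close to $\alpha e^{it}$ in $H^1$, we can write
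\[
\zeta=|\zeta|e^{i\phi},\qquad\phi(t+2\pi)=\phi(t)+2\pi,\qquad\|\dot\phi-1\|=O(\sqrt\eps).
\]
Now
\[
1=A(\zeta)=\frac1{2\pi}\int_0^{2\pi}|\zeta|^2\dot\phi\,\dd t=\|\zeta\|^2+O(\|P\|).
\]
It follows that $\big\||\zeta|^2-1\big\|=O(\eps^{3/2})$, and hence $\|\zeta-e^{i\phi}\|=O(\eps^{3/2})$.

\emph{Step 3: a monotone angle.} Let $\theta(t)=\sup_{s\le t}\phi(s)$, where $s$ ranges over the real line. The function $\theta-\phi$ is periodic, and it vanishes at the maximum points of $\phi(t)-t$. The set $\{\theta>\phi\}$ is thus a union of bounded open intervals $J$. On each of them $\theta$ is constant and equals the value of $\phi$ at both ends.

Hence $|J|=\int_J(1-\dot\phi)$, and the Cauchy--Schwarz inequality gives $|J|\le\int_J(1-\dot\phi)^2$. So $\{\theta>\phi\}$ has measure $O(\eps)$ in each period. Moreover, on $J$,
\[
0\le\theta-\phi\le\int_J\max\{0,-\dot\phi\}\le\int_J(1-\dot\phi)^2=O(\eps).
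\]
Therefore $\|\theta-\phi\|=O(\eps^{3/2})$, and so $\|\zeta-e^{i\theta}\|=O(\eps^{3/2})$.

\emph{Step 4: the coordinate $u$.} Choose $c_2,\lambda,\lambda'$ so that
\[
U=u-c_2-\lambda\zeta-\lambda'\bar\zeta
\]
has no Fourier modes $0,\pm1$. The equations for the modes $\pm1$ are
\[
\alpha_u=\lambda\alpha+\lambda'\ol{\wh h(-1)},\qquad\wh h_u(-1)=\lambda\wh h(-1)+\lambda'\bar\alpha .
\]
They have a bounded solution, which then determines $c_2$. The loop $U$ is obtained from $h_u-\lambda h-\lambda'\bar h$ by deleting three modes, so $\|\dot U\|=O(\sqrt\eps)$. Its real and imaginary parts belong to $\cP$. By \eqref{eq:key}, $\|U\|=O(\eps^{3/2})$.

The constraint $\int u\,\dd\zeta=0$ reads $2\pi i\lambda'+\int U\dd\zeta=0$, so $\lambda'=O(\eps^{3/2})$. Thus $\|u-c_2-\lambda\zeta\|=O(\eps^{3/2})$, and Step 3 gives the estimate for $u$.

Finally, for loops we have $|A(f)-A(f')|\le\|f-f'\|(\|\dot f\|+\|\dot f'\|)$. Applied to $u-c_2$ and $\lambda\zeta$, this gives $y(x)=|\lambda|^2+O(\eps^{3/2})$.
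\end{proof}

\section{The proof of the main result}\label{sec:proof}

We first show that the restriction of $V$ to $G^\Gamma$ has a well near $(z,y)=(k/j,1/j)$, for all large and comparable integers $j,k$. We then pass to a power of $G$ and place infinitely many wells at a prescribed level.

\subsection*{The wells of the optimal cost}

Fix $a_*>0$. In this subsection constants may depend on $a_*$. Let $N$ be large, and let $j,k$ be integers with
\begin{equation}\label{eq:range}
N\le j\le2N,\qquad a_*/2\le k/j\le2a_* .
\end{equation}
Put
\[
\beta=N^{-31},\qquad L_{j,k}=\frac{\Lambda k+1}j,\qquad
\rho_{j,k}(g)=\Big|z(g)-\frac kj\Big|+\Big|y(g)-\frac1j\Big| .
\]

\begin{proposition}\label{prop:wells}
There is $\kappa\in(0,1]$, depending only on $a_*$, such that the following hold for all sufficiently large $N$ and all $j,k$ satisfying \eqref{eq:range}.
\begin{enumerate}
\item[(i)] Some $g\in G^\Gamma$ has $\rho_{j,k}(g)=O(\beta/N)$ and $V(g)\le L_{j,k}+O(\beta/N)$.
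\item[(ii)] Every $g\in G^\Gamma$ with $\rho_{j,k}(g)\le\beta$ satisfies $V(g)\ge L_{j,k}+\kappa\,\rho_{j,k}(g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Define $q$ and $a$ by
\[
q=\frac{1-N^{-32}}k,\qquad aq=\frac{1+N^{-32}}j .
\]
Then $a=k/j+O(N^{-32})$. By \eqref{eq:mu}, both $\mu_+(k,q)$ and $\mu_-(j,aq)$ are positive and comparable to $N^{-32}N^{-1}N^{-10}=N^{-43}$. The right-hand side of \eqref{eq:balance} is comparable to $N^{-75}$. So \eqref{eq:balance} has a solution with $\varrho_\pm^2=O(N^{-32})$, and Lemma \ref{lem:loops} gives the required point.

\medskip
(ii) Write $z=z(g)$ and $y=y(g)$. Let $x_0$ be any path ending at $g$. We have to bound $\cE(x_0)$ from below, and since $\kappa\le1$ we may assume that $\cE(x_0)\le L_{j,k}+\beta$.

\emph{Step 1: normalisation.} By Lemma \ref{lem:fixed}, $x_0$ is a loop satisfying all the constraints. We translate it to have mean zero. The loop $\sigma x_0$ also ends at $g$. So we may assume that the area $a$ of the first coordinate of $x_0$ is at least the area of the second. Then $z/2\le a\le\cE(x_0)$, so $a$ is bounded above and below by positive constants.

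For large $N$, the loop $x=x_0/\sqrt a$ satisfies \eqref{eq:standing}. From now on, coordinates refer to $x$, and $\eps$ is its deviation. Lemma \ref{lem:first} and \eqref{eq:amp} give
\begin{equation}\label{eq:lower}
\cE(x_0)\ge\Lambda\max\{a,z\}+y+\frac{a\eps}{100},\qquad|z-a|\le a\eps .
\end{equation}
Since $\Lambda z+y\ge L_{j,k}-\Lambda\beta$, we obtain $\eps=O(\beta)$. Put $q=y(x)=y/a$. Then
\begin{equation}\label{eq:near}
a_+q=q=\frac1k+O(\beta),\qquad a_-q=y=\frac1j+O(\beta).
\end{equation}

\emph{Step 2: the resonance.} Take $c_1,c_2,\lambda,\theta$ from Lemma \ref{lem:second}. We apply \eqref{eq:scaled} to the translate of $x$ in which $\zeta_1$ and $u$ are replaced by $\zeta_1-c_1$ and $u-c_2$.

Consider first the right-hand side. Since $q$ is comparable to $1/N$, we have $\eps/q\to0$ as $N\to\infty$. By \eqref{eq:amp}, the loops $u/\sqrt q$ and $\xi_{76}$ are $o(1)$-close in $H^1$ to circles as in \eqref{eq:R}, the first of radius one. The functional $R$ is translation-invariant, Lipschitz on bounded subsets of $H^1$, and homogeneous of degree $150$ in $u$. Hence
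\[
a^{70}R(x)=a^{70}q^{75}(R_0+o(1))\ge cN^{-75}
\]
for a constant $c>0$.

Now consider the left-hand side. Each product in $K^\pm_\nu(\zeta_2,u-c_2)$ has at least six factors involving $\zeta_2$, and $\|\zeta_2\|_\infty=O(\sqrt\eps)$. These terms contribute $O(\eps^4)$.

In the remaining terms, replace $(\zeta_1-c_1,u-c_2)$ by $(e^{i\theta},\lambda e^{i\theta})$, and then $|\lambda|^2$ by $q$. The kernels are polynomials in bounded quantities. By Lemma \ref{lem:second} and the Cauchy--Schwarz inequality, the error is
\[
O\big(\eps^{3/2}\|\dot v_\pm\|^2\big)=O(\eps^{5/2}).
\]
Put $v_{\pm,n}=\int e^{in\theta}\dd v_\pm$. By (C1) and Lemma \ref{lem:second}, $v_{\pm,n}=O(\eps^{3/2}\|\dot v_\pm\|)$ for $|n|\le7$. So the error in Lemma \ref{lem:symbol} is also $O(\eps^{5/2})$. Using Lemma \ref{lem:kernels}, we arrive at
\[
\sum_{|n|>7}\mu_\pm(n,a_\pm q)\,|v_{\pm,n}|^2\ \ge\ cN^{-75}-O(\eps^{5/2}).
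\]
Since $\eps^{5/2}=O(N^{-77.5})$, the right-hand side is positive for large $N$. Hence, for each sign, $\mu_\pm(n,a_\pm q)>0$ for some integer $n$.

\emph{Step 3: conclusion.} By \eqref{eq:near}, $|1/q-k|<\frac12$ and $|1/y-j|<\frac12$ for large $N$. In view of \eqref{eq:sign}, Step 2 forces
\[
k<\frac1q<k+\frac12,\qquad j-\frac12<\frac1y<j .
\]
Thus $y>1/j$ and $a=y/q>k/j$. Now \eqref{eq:lower} gives
\[
\cE(x_0)-L_{j,k}\ \ge\ \Lambda\Big|a-\frac kj\Big|+\Big|y-\frac1j\Big|+\frac{|z-a|}{100}\ \ge\ \frac{\rho_{j,k}(g)}{100}.
\]
This proves (ii), with $\kappa=1/100$.
\end{proof}

\subsection*{The choice of the levels}

The wells have depth of order $N^{-31}$, which is much smaller than the gaps between their levels. Sums of $62$ levels are dense enough.

\begin{lemma}\label{lem:levels}
Let $L>0$ and $a_*=L/(62\Lambda)$. For a large integer $H$ put $j_\nu=H(H+\nu)$, where $0\le\nu\le61$. Then there are integers $k_\nu=a_*j_\nu+O(H)$ such that
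\[
\sum_{\nu=0}^{61}L_{j_\nu,k_\nu}=L-\frac\kappa2H^{-62}+O(H^{-63}).
\]
\end{lemma}

\begin{proof}
Start with $k_\nu=\lfloor a_*j_\nu\rfloor$. The sum then differs from $L-\frac\kappa2H^{-62}$ by $O(H^{-2})$.

Let $1\le m\le61$ and $b\in\Z$. Adding $b(-1)^\nu\binom m\nu$ to each $k_\nu$ changes the sum by
\[
\Lambda b\sum_{\nu=0}^m\frac{(-1)^\nu}{j_\nu}\binom m\nu=\frac{\Lambda b\,m!}{H^2(H+1)\cdots(H+m)} .
\]
The coefficient of $b$ is comparable to $H^{-m-2}$. So a suitable $b=O(H)$ reduces an error $O(H^{-m-1})$ to an error $O(H^{-m-2})$. We do this successively for $m=1,\dots,61$.
\end{proof}

\subsection*{The proof of Theorem \ref{thm:main}}

Let $\GG=G^{62}$, with the product sub-Riemannian structure. The finite $2$-group $\Gamma^{62}$ acts on $\GG$ by isometric automorphisms, and its fixed set is $Y=(G^\Gamma)^{62}$. Energy is additive in a product. So for $g=(g_0,\dots,g_{61})$,
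\[
\frac{d(\one,g)^2}{4\pi^2}=\sum_\nu V(g_\nu).
\]

By left invariance it suffices to consider balls centred at $\one$. Fix $r>0$, put $L=r^2/(4\pi^2)$, and let $X$ be either $B(\one,r)$ or $\ol B(\one,r)$.

For each large integer $H$, take $j_\nu,k_\nu$ from Lemma \ref{lem:levels}. They satisfy \eqref{eq:range} with $N=H^2$, and then $\beta=H^{-62}$. Define
\[
X_H=\Big\{g\in X\cap Y:\ \max_\nu\rho_{j_\nu,k_\nu}(g_\nu)<\beta\Big\}.
\]
For large $H$ these sets have three properties.

First, $X_H$ is non-empty. Indeed, the points $g_\nu$ given by Proposition \ref{prop:wells}(i) satisfy $\rho_{j_\nu,k_\nu}(g_\nu)<\beta$ and
\[
\sum_\nu V(g_\nu)\le L-\frac\kappa2\beta+o(\beta)<L .
\]

Second, $X_H$ is open and closed in $X\cap Y$. It is clearly open. If $g\in Y$ and $\max_\nu\rho_{j_\nu,k_\nu}(g_\nu)=\beta$, then Proposition \ref{prop:wells}(ii) gives
\[
\sum_\nu V(g_\nu)\ge\sum_\nu L_{j_\nu,k_\nu}+\kappa\beta=L+\frac\kappa2\beta+o(\beta)>L ,
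\]
so $g\notin X$. Thus the strict inequality defining $X_H$ may be replaced by a weak one.

Third, the sets $X_H$ are pairwise disjoint, because $|y(g_0)-H^{-2}|<H^{-62}$ on $X_H$.

Their characteristic functions are therefore linearly independent elements of $\check H^0(X\cap Y;\Z_2)$, and this space is infinite-dimensional. The set $X$ is invariant under $\Gamma^{62}$, and its fixed set is $X\cap Y$. By Theorem \ref{thm:smith}, $X$ has infinite topological type.

It remains to treat the sphere. It is a compact subset of $\GG\cong\R^n$, and $B(\one,r)$ is open and closed in its complement. The complement thus has infinite-dimensional homology over $\Z_2$. By Theorem \ref{thm:top}(a), the sphere has infinite topological type. \qed

\subsection*{The proof of Corollary \ref{cor:main}}

(a) \v Cech cohomology is a homotopy invariant, and it is finite-dimensional for finite complexes. The statements about local contractibility follow from Theorem \ref{thm:top}(b).

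(b) The number $\delta$ and the coefficients of the kernels are rational. Up to overall factors that are powers of $\pi$, the functions $y,z$ and a spanning set of $\cW$ are polynomials with rational coefficients in the standard exponential coordinates on $\F$. Hence $\cN$ is defined over $\mathbb Q$, and the Lie algebra of $\GG$ has a rational form. By Malcev's criterion \cite[Theorem 2.12]{Ra}, $\GG$ has a cocompact lattice.

The left-invariant structure descends to the quotient by the left action of the lattice, where it is analytic and equiregular. By compactness there is $r_0>0$ such that the covering map is injective on every ball of radius $r_0$. It maps balls and spheres of smaller radius homeomorphically onto those of the quotient.

(c) Suppose that the unit sphere of $\F$ is definable in an o-minimal structure. Dilations are polynomial, so the distance from $\one$ in $\F$ is definable. The distance from $\one$ in $G$ is its infimum over the fibres of $\F\to G$, which is a linear map in exponential coordinates. Hence the closed balls of $\GG$ are definable. A compact definable set is homeomorphic to a finite polyhedron \cite[Chapter 8]{vdD}. This contradicts Theorem \ref{thm:main}. \qed

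\appendix
\section{Topology}

We state here the classical results used in Section \ref{sec:proof}. All coefficients are in $\Z_2$.

\begin{theorem}[Smith--Floyd inequality]\label{thm:smith}
Let a finite $2$-group $\Gamma$ act by homeomorphisms on a locally compact subset $X$ of a Euclidean space. Then
\[
\sum_m\dim\check H^m(X^\Gamma)\le\sum_m\dim\check H^m(X).
\]
\end{theorem}

For a group of order two this is \cite[Theorem III.7.9]{Br}, which applies because $X$ is paracompact and of finite covering dimension. The general case follows by induction. One chooses a central subgroup of order two and lets the quotient group act on its fixed set.

\begin{theorem}\label{thm:top}
Let $X\subset\R^n$ be compact and non-empty.
\begin{enumerate}
\item[(a)] (Alexander duality.) $\wt H_m(\R^n\setminus X)\cong\check H^{n-m-1}(X)$ for all $m$.
\item[(b)] If $X$ is locally contractible, then it is a retract of a finite complex. In particular, $\check H^*(X)$ is finite-dimensional.
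\end{enumerate}
\end{theorem}

For (a) see \cite[Section VIII.8]{D}. For (b) see \cite[Theorem A.7 and Corollary A.8]{H}.

\end{document}
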